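\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\wG}{\widehat{G}}

\begin{document}

\title{Finitely presented groups isomorphic to their direct squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every finitely generated group $G$, we embed the space of subgroups $\Sub(G)$ in the space of $2$-generated marked groups so that conjugate subgroups have isomorphic images and every group in the image contains $G$, has property (T), and is isomorphic to its direct square. The image of $H\le G$ is finitely presented exactly when $G$ is recursively presented and $H$ is finitely generated. This strengthens a theorem of Osin and shows that a non-trivial finitely presented group can be isomorphic to its direct square. We also construct an embedding under which non-conjugate subgroups have non-isomorphic images. It follows that the isomorphism relation on $2$-generated Kazhdan groups is a universal countable Borel equivalence relation.
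\end{abstract}

\section{Introduction}

A marked group is a group equipped with a finite ordered generating set. Marked groups form a Polish space $\G$, in which two points are close if the corresponding Cayley graphs agree on a large ball. We write $\G_n$ for the subspace of groups marked by $n$ generators. The definitions are recalled in Section~\ref{Sec:marked}.

\begin{defn}[Osin \cite{Osi21}]
A finitely generated group $G$ is called \emph{condensed} if the set of marked groups isomorphic to $G$ has no isolated points.
\end{defn}

Condensed groups are the obstruction to smoothness of the isomorphism relation on closed invariant subsets of $\G$, and they give rise to uncountable families of elementarily equivalent finitely generated groups \cite{Osi21}. The basic examples are the non-trivial finitely generated groups $Q$ such that $Q\cong Q\times Q$. Such groups were constructed by Tyrer Jones \cite{Jon} and Meier \cite{Mei}. Very recently, an example with Kazhdan's property (T) was obtained in \cite[Theorem 5.3]{T26} from a finitely generated ring isomorphic to its direct square.

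Whether a non-trivial \emph{finitely presented} group can be isomorphic to its direct square is an old question; see \cite[Problem (FP2)]{BMS}. The Kourovka Notebook \cite{Kou} asks the weaker question of whether a finitely presented group $Q$ can be isomorphic to $Q\times P$ with $P\ne 1$. The closest result known to us is due to Baumslag and Miller \cite{BM}, who found a non-trivial finitely presented group that maps onto its direct square.

The first finitely presented condensed groups were obtained by Osin \cite{Osi23} in a different way. Let $\Sub(G)$ be the space of subgroups of a finitely generated group $G$. The main theorem of \cite{Osi23} provides a continuous injection $f\colon\Sub(G)\to\G$ such that conjugate subgroups have isomorphic images and $f(H)$ is finitely presented whenever $G$ is finitely presented and $H$ is finitely generated. The groups $f(H)$ are HNN-extensions of $G$. They map onto $\mathbb Z$, so they neither have property (T) nor are isomorphic to their squares. Our main result strengthens this theorem as follows.

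\begin{thm}\label{main}
Let $G$ be a finitely generated group. There exists a continuous injective map $f\colon\Sub(G)\to\G_2$ with the following properties.
\begin{enumerate}
\item[(a)] If $H,K\le G$ are conjugate, then $f(H)\cong f(K)$.
\item[(b)] $f(H)$ is finitely presented if and only if $G$ is recursively presented and $H$ is finitely generated.
\item[(c)] For every $H\le G$, the group $f(H)$ is infinite, contains $G$, has property (T), and satisfies $f(H)\cong f(H)\times f(H)$. In particular, it is condensed.
\end{enumerate}
\end{thm}

The number of generators is optimal since $\G_1$ is countable. The assumption on $G$ in (b) is unavoidable as long as $f(H)$ contains $G$. Taking for $G$ the universal finitely presented group of Higman \cite{Hig} and letting $H=\{1\}$, we answer both questions mentioned above.

\begin{cor}\label{cor:square}
There exists a finitely presented, $2$-generated group $Q$ with property (T) such that $Q\cong Q\times Q$ and every finitely generated recursively presented group embeds in $Q$.
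\end{cor}

Finitely presented non-Hopfian groups with property (T) were first constructed by Cornulier \cite{Cor}. Our second theorem supplies the converse to (a), which is not asserted in \cite{Osi23}. The price is a weaker form of (c).

\begin{thm}\label{red}
Let $G$ be a finitely generated group. There exists a continuous injective map $f\colon\Sub(G)\to\G_2$ with the following properties.
\begin{enumerate}
\item[(a)] $f(H)\cong f(K)$ if and only if $H$ and $K$ are conjugate in $G$.
\item[(b)] $f(H)$ is finitely presented if and only if $G$ is recursively presented and $H$ is finitely generated.
\item[(c)] For every $H\le G$, the group $f(H)$ is condensed, contains $G$, and has property (T).
\end{enumerate}
\end{thm}

A countable Borel equivalence relation is \emph{universal} if every countable Borel equivalence relation is Borel reducible to it. Thomas and Velickovic \cite{TV} proved that conjugacy on $\Sub(F_2)$ is universal, and they deduced the same for isomorphism on $\G$. Groups with property (T) form an open subset of $\G$ \cite{Sha}, and isomorphism on this subset was known to be weakly universal (see \cite{TW}). Theorem~\ref{red} for $G=F_2$ immediately gives the stronger statement.

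\begin{cor}
The isomorphism relation on the space of $2$-generated marked groups with property (T) is a universal countable Borel equivalence relation.
\end{cor}

We have not been able to find one map satisfying both Theorem~\ref{main} and Theorem~\ref{red}. Nor do we know whether recursive presentability can be dropped from (b) if $f(H)$ is not required to contain $G$.

As in \cite{T26}, we obtain groups from rings. The main new ingredient is a non-zero \emph{finitely presented} ring $\Lambda\cong\Lambda\times\Lambda$, constructed in Section~\ref{Sec:ring}. A reader who only wants a finitely presented group isomorphic to its square needs just that section, Theorem~\ref{known}~(a), and Lemma~\ref{basic}~(a).

\section{Spaces of subgroups and marked groups}\label{Sec:marked}

For a countable group $G$, the set $\Sub(G)$ carries the topology induced from the product space $2^G$. The space $\G_n$, introduced by Grigorchuk \cite{Gri}, is the subspace of $\Sub(F_n)$ formed by normal subgroups. Here $F_n$ is free with a fixed basis, and $N\lhd F_n$ is identified with the group $F_n/N$ marked by the image of the basis. Appending a trivial generator embeds $\G_n$ in $\G_{n+1}$, and $\G$ is the union of these spaces.

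If $P$ is a group with a fixed generating pair, then $N\mapsto P/N$ is a continuous injection from the space of normal subgroups of $P$ to $\G_2$. Both of our maps will be obtained in this way.

\begin{lem}\label{family}
Let $G$ be a countable group and let $P$ be a group with a fixed generating pair. Suppose that normal subgroups $N_H\lhd P$, where $H\in\Sub(G)$, satisfy the following conditions.
\begin{enumerate}
\item[(i)] For every $x\in P$, the set $\{H\mid x\in N_H\}$ is clopen.
\item[(ii)] $N_H\le N_K$ if and only if $H\le K$.
\end{enumerate}
Then the map $H\mapsto P/N_H\in\G_2$ is continuous and injective. If $P/N_H$ is finitely presented, then $H$ is finitely generated.
\end{lem}

\begin{proof}
The first claim is clear. If $P/N_H$ is finitely presented, then $N_H$ is the normal closure of a finite set. Write $H$ as an increasing union of finitely generated subgroups $H_i$. Since $H_i\to H$, this finite set lies in $N_{H_i}$ for large $i$ by (i). Hence $N_H\le N_{H_i}$, and $H=H_i$ by (ii).
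\end{proof}

We use two facts from \cite[Section 6.1]{Osi21}. First, the isomorphism class of a finitely generated group is either discrete or has no isolated points. Second, a non-trivial finitely generated group isomorphic to its direct square is condensed.

\section{Steinberg groups and their affine extensions}

From now on, $k$ is the field with two elements. Algebras are associative unital $k$-algebras, tensor products are taken over $k$, and modules are left modules unless stated otherwise. We write $[g,h]=ghg^{-1}h^{-1}$ and ${}^gh=ghg^{-1}$.

For an algebra $R$ and $n\ge3$, the \emph{Steinberg group} $\St_n(R)$ has generators $x_{ij}(r)$, where $1\le i\ne j\le n$ and $r\in R$, and relations
\begin{align*}
x_{ij}(r)x_{ij}(r')&=x_{ij}(r+r'),\\
[x_{ij}(r),x_{jl}(r')]&=x_{il}(rr') &&\text{if } i\ne l,\\
[x_{ij}(r),x_{lm}(r')]&=1 &&\text{if } j\ne l \text{ and } i\ne m.
\end{align*}
Sending $x_{ij}(r)$ to the elementary matrix $1+rE_{ij}$ defines a homomorphism $g\mapsto\bar g$ to $\GL_n(R)$. Thus $\St_n(R)$ acts on the set of columns $M^n$ for every $R$-module $M$. The matrices $\bar g$ generate the ring $M_n(R)$, so additive maps commuting with $\St_n(R)$ are the same as $M_n(R)$-linear maps. For a left ideal $I$ of $R$, we denote by $I^n\subseteq R^n$ the set of columns with entries in $I$. If $I$ is finitely generated, then $I^n$ is a finitely generated $\St_n(R)$-module.

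We rely on the following published results.

\begin{thm}\label{known}
\begin{enumerate}
\item[(a)] {\rm (Krsti\'c--McCool \cite[Theorem 3]{KM})} If $R$ is a finitely presented ring and $n\ge4$, then $\St_n(R)$ is finitely presented.
\item[(b)] {\rm (Ershov--Jaikin-Zapirain \cite[Section 6]{EJ})} If $R$ is a finitely generated ring and $n\ge3$, then $\St_n(R)$ has property (T).
\item[(c)] {\rm (Steinberg; see \cite[\S9]{Mil})} For $n\ge5$, the map $\St_n(k)\to\SL_n(k)$ is an isomorphism.
\item[(d)] {\rm (\cite{BDH,BDM,Hig})} Every finitely generated group $G$ embeds in a finitely generated acyclic group. If $G$ is recursively presented, the latter can be chosen finitely presented.
\end{enumerate}
\end{thm}

For fixed $j$, the elements $x_{ij}(r)$ generate the $j$th \emph{column subgroup}. It maps injectively to $\GL_n(R)$ and is normalized by all $x_{lm}(r)$ with $l,m\ne j$. The same holds for the similarly defined \emph{row subgroups}. The next lemma collects some standard facts.

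\begin{lem}\label{basic}
Let $n\ge4$.
\begin{enumerate}
\item[(a)] The projections induce an isomorphism $\St_n(R_1\times R_2)\to\St_n(R_1)\times\St_n(R_2)$.
\item[(b)] If $R$ has no non-zero finite quotient rings, then $\St_n(R)$ has no proper subgroups of finite index.
\item[(c)] Every acyclic subgroup $C\le R^\times$ embeds in $\St_n(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The inclusions of $R_1$ and $R_2$ induce homomorphisms from $\St_n(R_1)$ and $\St_n(R_2)$ to $\St_n(R_1\times R_2)$, whose images generate the latter group. Let $r_1\in R_1$ and $r_2\in R_2$. Since $R_1R_2=R_2R_1=0$, the element $x_{ij}(r_1)$ commutes with $x_{lm}(r_2)$ whenever $(l,m)\ne(j,i)$. It then also commutes with $x_{ji}(r_2)=[x_{jh}(r_2),x_{hi}(1_{R_2})]$. So the two images commute, and we obtain the inverse map.

(b) Let $N$ be a normal subgroup of finite index. By the commutator relations, the set $\{r\mid x_{ij}(r)\in N\}$ is a two-sided ideal independent of $i$ and $j$. It has finite index, so it equals $R$.

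(c) Let $S$ be the subgroup generated by all $x_{ij}(r)$ with $i,j<n$. An element of $S$ with trivial matrix centralizes the $n$th row and column subgroups, and hence is central in $\St_n(R)$. For $g\in R^\times$, the matrix $\diag(g,g^{-1})$ is a product of elementary matrices. Since $C$ is perfect and
$$
\diag([g,h],1,1)=[\diag(g,g^{-1},1),\diag(h,1,h^{-1})],
$$
the image of $S$ contains $\diag(g,1,\dots,1)$ for all $g\in C$. Thus $S$ contains a central extension of $C$, which splits because $H_1(C)=H_2(C)=0$.
\end{proof}

The proof of the following lemma adapts the spacing trick of B.~H.~Neumann and H.~Neumann \cite{NN}.

\begin{lem}\label{twogen}
Let $R$ be a finitely generated algebra. For all sufficiently large odd $n$, the group $\St_n(R)$ is generated by two elements $\sigma$, $u$ such that $\sigma^n=1$ and $\bar\sigma$ is a permutation matrix.
\end{lem}

\begin{proof}
Indices are read modulo $n$. Using Theorem~\ref{known}~(c), let $\sigma$ be the image of the permutation matrix of $i\mapsto i+1$ under $\SL_n(k)\cong\St_n(k)\to\St_n(R)$. Then $\sigma^n=1$ and
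$$
{}^\sigma x_{ij}(r)=x_{i+1,j+1}(r).
$$
Indeed, it suffices to check the analogous formula for a transposition $x_{lm}(1)x_{ml}(1)x_{lm}(1)$. If $\{i,j\}\ne\{l,m\}$, it can be checked on matrices inside a row or column subgroup. The remaining case follows by writing $x_{ij}(r)$ as a commutator.

Let $r_0=r_1=1,r_2,\dots,r_m$ generate $R$. Put $s_j=3^{j+1}$, assume that $n>2s_m$, and let
$$
u=\prod_{j=0}^m x_{s_j,s_j+1}(r_j).
$$
The factors of $u$ commute with each other. The $j$th factor of $u$ commutes with the $l$th factor of $\sigma^du\sigma^{-d}$ unless $d\equiv s_j-s_l\pm1\pmod n$. The numbers $s_j-s_l$ with $j\ne l$ are distinct non-zero multiples of $3$, and $|s_j-s_l\pm1|<n/2$. Therefore, for $j\ge1$ and $d=s_j-s_0+1$, only the $j$th factor of $u$ and the $0$th factor of $\sigma^du\sigma^{-d}$ can fail to commute. This gives
$$
[u,\sigma^du\sigma^{-d}]=x_{s_j,s_j+2}(r_j).
$$
Thus $\langle\sigma,u\rangle$ contains $x_{i,i+2}(r_j)$ for all $i$ and $j$. Taking commutators with the elements $x_{i,i+2}(1)$ and using that $n$ is odd, we obtain $x_{il}(r_j)$ for all $i\ne l$. These elements generate $\St_n(R)$.
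\end{proof}

\begin{lem}\label{affine}
Let $R$ be a finitely generated algebra, let $n\ge4$, and let $V$ be a vector space over $k$ of dimension at most $n$. Then the group $(V\otimes R^n)\rtimes\St_n(R)$, where $\St_n(R)$ acts on the second tensor factor, has property (T). If $R$ is finitely presented, so is this group.
\end{lem}

\begin{proof}
Let $S=\St_n(R)$ and let $T=\left(\begin{smallmatrix}R&R\\0&k\end{smallmatrix}\right)$, a finitely generated algebra. View matrices over $T$ as block triangular matrices. The map $\St_n(T)\to\GL_n(T)$ and the projection $\St_n(T)\to S$ together give a homomorphism
$$
\St_n(T)\to M_n(R)\rtimes(S\times\SL_n(k)),
$$
where $(g,h)$ acts on $M_n(R)$ by $X\mapsto\bar gXh^{-1}$. Its image contains $S$, $\SL_n(k)$, and the matrices $rE_{ij}$ with $i\ne j$, so it is surjective. By Theorem~\ref{known}~(b), the target has property (T). So does its finite index subgroup $M_n(R)\rtimes S=(k^n\otimes R^n)\rtimes S$, which maps onto $(V\otimes R^n)\rtimes S$.

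Now let $R$ be finitely presented, and let $X\ni1$ be a finite generating set of $R$. Take a finite presentation of $S$ and add generators $v_i$, for $v\in V$ and $1\le i\le n$, and relations
$$
v_iw_i=(v+w)_i,\quad [v_i,w_j]=1,\quad [x_{ij}(1),v_j]=v_i,\quad [x_{ij}(r),v_l]=1\ \ (r\in X,\ l\ne j).
$$
The resulting finitely presented group $D$ maps to $(V\otimes R^n)\rtimes S$ via $v_i\mapsto v\otimes e_i$, where $e_1,\dots,e_n$ is the standard basis of $R^n$. We construct the inverse map.

Since $x_{ij}(rr')=[x_{ih}(r),x_{hj}(r')]$ for $h\notin\{i,j,l\}$, the last family of relations holds in $D$ for all $r\in R$. Fix $v\in V$ and let $y_{ij}(r)=[x_{ij}(r),v_j]$. This element commutes with $w_l$ if $l\ne j$, and with $x_{lm}(r')$ if $l\ne j$ and $m\notin\{i,j\}$. For distinct $i,h,j$, we conjugate $v_j$ by both sides of the equality $x_{ih}(r)x_{hj}(r')=x_{ij}(rr')x_{hj}(r')x_{ih}(r)$ and obtain
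\begin{equation}\label{conj}
{}^{x_{ih}(r)}y_{hj}(r')={}^{x_{ij}(rr')}y_{hj}(r')\cdot y_{ij}(rr').
\end{equation}
For $r'=1$, this reads $y_{ih}(r)v_h=v_hy_{ij}(r)=y_{ij}(r)v_h$. Hence $y_{ij}(r)$ does not depend on $j$, and we denote it by $y_i(r,v)$.

As $n\ge4$, a suitable choice of $j$ now shows that $y_i(r,v)$ commutes with every $w_l$ and with every $x_{lm}(r')$ such that $m\ne i$. Consequently, all elements $y_i(r,v)$ commute with each other. The identities
$$
[gg',h]={}^g[g',h]\,[g,h],\qquad [g,hh']=[g,h]\,{}^h[g,h']
$$
show that $y_i(r,v)$ is additive in $r$ and in $v$. Finally, (\ref{conj}) becomes
$$
{}^{x_{ih}(r)}y_h(r',v)=y_h(r',v)\,y_i(rr',v).
$$
Thus $v\otimes re_i\mapsto y_i(r,v)$ is an $S$-equivariant homomorphism $V\otimes R^n\to D$. Since $y_i(1,v)=v_i$, it extends to the required inverse.
\end{proof}

\section{Constructing a finitely presented ring isomorphic to its direct square}\label{Sec:ring}

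\begin{thm}\label{ring}
There exists a non-zero finitely presented algebra $\Lambda$ such that $\Lambda\cong\Lambda\times\Lambda$. Moreover, $\Lambda\cong\Lambda\oplus\Lambda$ as a left $\Lambda$-module.
\end{thm}

The idea is to introduce a generator $p$ that behaves like an infinite diagonal matrix $\diag(z_0,z_1,\dots)$ with central idempotent entries. Setting $z_0$ equal to $0$ or $1$ and shifting the other entries should then give the same ring back. To make all entries central, we ask $p$ to commute with $y'=\diag(y,y,\dots)$ for every generator $y$. This appears to require infinitely many generators $y',y'',\dots$, but $y''$ is conjugate to $y'$ by an element independent of $y$. The map $y\mapsto y'$ is familiar from the infinite sum rings of Wagoner \cite{Wag}, and the conjugacy is a ring version of the conjugacy idempotents of Freyd and Heller \cite{FH}.

We turn to the formal definition. Consider the sets of letters
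$$
X=\{a,b,c,d,q,r,\tau\},\qquad X'=\{x'\mid x\in X\},\qquad Y=X\cup X'\cup\{s,t\},
$$
and one more letter $p$. To every $y\in Y\cup\{p\}$ we assign a word $y^\sharp$:
$$
x^\sharp=x',\quad (x')^\sharp=cx'd\quad(x\in X),\qquad s^\sharp=\tau s\tau,\quad t^\sharp=\tau t\tau,\quad p^\sharp=\tau p\tau .
$$
Note that $p$ does not occur in $y^\sharp$ for $y\in Y$. Let $\Lambda$ be the algebra over the commutative ring $k[\lambda^{\pm1}]$ with generators $Y\cup\{p\}$ and relations
\begin{gather}
ab=st=\tau^2=1,\qquad at=sb=0,\qquad ba+ts=1,\label{R1}\\
q=ba+\lambda tqs,\qquad r(q-1+ba)=(q-1+ba)r=1,\label{R2}\\
p^2=p,\qquad pq=qp,\label{R3}\\
y^\sharp=bya+ty^\sharp s,\qquad y^\sharp p=py^\sharp\qquad(y\in Y\cup\{p\}).\label{R4}
\end{gather}
Clearly, $\Lambda$ is finitely presented as a $k$-algebra and as a ring. We write $e=ba$. By (\ref{R1}), $e$ is an idempotent, $ts=1-e$, and $et=se=0$.

\begin{lem}\label{nonzero}
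The algebra $\Lambda$ is non-zero.
\end{lem}

\begin{proof}
Let $W$ be the vector space over the field $k(\lambda)$ whose basis is the set of infinite sequences of non-negative integers. We write $(n,\omega)$ for the sequence obtained by prepending $n$ to $\omega$, and we fix a bijection $\pi$ from pairs of non-negative integers to non-negative integers. Define operators on $W$ by
\begin{align*}
b\,\omega&=(0,\omega), & a(0,\omega)&=\omega, & a(n+1,\omega)&=0,\\
t(n,\omega)&=(n+1,\omega), & s(0,\omega)&=0, & s(n+1,\omega)&=(n,\omega),\\
q(n,\omega)&=\lambda^n(n,\omega), & \tau(m,n,\omega)&=(n,m,\omega), & c(\pi(m,n),\omega)&=(m,n,\omega).
\end{align*}
The operator $q-1+ba$ is diagonal, with non-zero eigenvalues $1$ and $\lambda^n-1$ for $n\ge1$. Let $r$ be its inverse and let $d=c^{-1}$. Then (\ref{R1}) and (\ref{R2}) hold.

For any operator $y$, define $y'$ by $y'(n,\omega)=(n,y\omega)$, where the right side is expanded linearly. This specifies the action of $X'$. Evaluating on the basis, we see that
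$$
y'=bya+ty's,\qquad y''=cy'd,\qquad s'=\tau s\tau,\qquad t'=\tau t\tau .
$$
In particular, the word $y^\sharp$ acts as $y'$ for every $y\in Y$. Letting $p$ act as $0$, we satisfy (\ref{R3}) and (\ref{R4}). Thus $W$ is a non-zero $\Lambda$-module.
\end{proof}

We say that $u\in\Lambda$ \emph{amplifies} $v\in\Lambda$ if
$$
u=bva+tus\qquad\text{and}\qquad up=pu.
$$
Thus (\ref{R4}) says that $y^\sharp$ amplifies $y$. By (\ref{R1}), the pairs $(u,v)$ such that $u$ amplifies $v$ form a unital $k[\lambda^{\pm1}]$-subalgebra of $\Lambda\times\Lambda$, and every such pair satisfies
\begin{equation}\label{amp}
ut=tu,\qquad us=su,\qquad ub=bv,\qquad au=va.
\end{equation}

\begin{lem}\label{central}
The element $z=apb$ is a central idempotent, and $ep=pe=ze$.
\end{lem}

\begin{proof}
For every generator $y\in Y\cup\{p\}$, we obtain from (\ref{R4}) and (\ref{amp}) that
$$
yz=yapb=ay^\sharp pb=apy^\sharp b=apby=zy.
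$$
So $z$ is central. Multiplying the first relation in (\ref{R2}) by $t$, $s$, and $e$, we get
\begin{equation}\label{q}
qt=\lambda tq,\qquad sq=\lambda qs,\qquad qe=eq=e.
\end{equation}
Let $h=q-1$. Then $he=eh=0$ and $r=(h+e)^{-1}$. It follows that $re=er=e$ and $rh=hr=1-e$. Since $p$ commutes with $h$, we have
$$
ep(1-e)=ephr=ehpr=0,\qquad (1-e)pe=rhpe=rphe=0.
$$
Hence $ep=pe=epe=bza=ze$. Finally, $z^2=apepb=aep^2b=z$.
\end{proof}

\begin{lem}\label{endo}
Suppose that $\tilde p$ belongs to the subalgebra generated by $s$, $t$, $p$, and that $\tilde p$ is an idempotent commuting with $q$. Then $\Lambda$ has an endomorphism that fixes $\lambda$ and $Y$ pointwise and sends $p$ to $\tilde p$.
\end{lem}

\begin{proof}
Relations (\ref{R1}) and (\ref{R2}) do not involve $p$, and (\ref{R3}) holds for $\tilde p$ by assumption. An element that amplifies something commutes with $s$, $t$, and $p$, and hence with $\tilde p$. So (\ref{R4}) is preserved for $y\in Y$.

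It remains to consider $y=p$. Write $\tilde p=w(s,t,p)$, where $w$ is a non-commutative polynomial. Since $\tau^2=1$, we have $\tau\tilde p\tau=w(s^\sharp,t^\sharp,p^\sharp)$, and this element amplifies $w(s,t,p)=\tilde p$. Therefore $\tau\tilde p\tau=b\tilde pa+t(\tau\tilde p\tau)s$, and $\tau\tilde p\tau$ commutes with $\tilde p$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ring}]
Consider the elements $tps+ie$, where $i\in\{0,1\}$, and $spt$. They lie in the subalgebra generated by $s$, $t$, $p$, and they commute with $q$ by (\ref{R3}) and (\ref{q}). The first two are idempotents by (\ref{R1}) and (\ref{R3}). So is the third, because Lemma~\ref{central} gives
$$
(spt)^2=sp(1-e)pt=s(1-e)pt=spt.
$$
By Lemma~\ref{endo}, there are endomorphisms $\psi_0$, $\psi_1$, $\phi$ of $\Lambda$ fixing $\lambda$ and $Y$ such that
$$
\psi_i(p)=tps+ie,\qquad \phi(p)=spt.
$$
We compute
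\begin{align*}
\psi_i(\phi(p))&=s(tps+ie)t=p,\\
\psi_i(z)&=a(tps+ie)b=i,\\
\phi(\psi_i(p))&=(1-e)p(1-e)+ie=p-(z-i)e.
\end{align*}
By the first line, $\psi_i\circ\phi$ is the identity, so $\psi_i$ is surjective. By the second, the kernel of $\psi_i$ contains the two-sided ideal $(z-i)\Lambda$. By the third, $\phi(\psi_i(x))\equiv x$ modulo this ideal for all $x\in\Lambda$. Hence $\ker\psi_i=(z-i)\Lambda$. As $z$ is a central idempotent,
$$
(\psi_0,\psi_1)\colon\Lambda\to\Lambda\times\Lambda
$$
is an isomorphism. By (\ref{R1}), the map $x\mapsto(xb,xt)$ is an isomorphism of modules $\Lambda\to\Lambda\oplus\Lambda$, with inverse $(x,y)\mapsto xa+ys$.
\end{proof}

\begin{rem}
The group $\St_4(\Lambda)$ is infinite, as $\Lambda$ is. It is finitely presented by Theorem~\ref{known}~(a) and isomorphic to its direct square by Lemma~\ref{basic}~(a).
\end{rem}

\section{Proof of Theorem \ref{main}}\label{Sec:main}

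Using Theorem~\ref{known}~(d), embed $G$ in a finitely generated acyclic group $\wG$, which we choose to be finitely presented if $G$ is recursively presented. Let $R=\Lambda\otimes k[\wG]$. This algebra is finitely generated, and it is finitely presented whenever $\wG$ is. For $H\le G$, let $I_H$ be the left ideal of $R$ generated by $\{h-1\mid h\in H\}$. Then
$$
R/I_H\cong\Lambda\otimes k[\wG/H].
$$
Fix a large odd $n$ and elements $\sigma$, $u$ as in Lemma~\ref{twogen}, and let
$$
P=R^n\rtimes\St_n(R),\qquad f(H)=P/I_H^n=(R/I_H)^n\rtimes\St_n(R).
$$

The column $\mathbf 1=(1,\dots,1)^T$ generates $R^n$ as a $\St_n(R)$-module. It has order $2$ in $P$ and commutes with $\sigma$, whose order is odd. So the cyclic group generated by the product $\mathbf 1\sigma$ contains both factors, and $P=\langle\mathbf 1\sigma,u\rangle$. We mark $f(H)$ by the image of this pair.

An element $\sum_g c_g\otimes g\in R$ lies in $I_H$ if and only if the coefficients $c_g$ sum to zero over each left coset of $H$. This depends only on which of finitely many elements $g^{-1}g'$ belong to $H$. Furthermore, $g-1\in I_H$ if and only if $g\in H$. Thus Lemma~\ref{family} applies to the subgroups $N_H=I_H^n$, and $f$ is continuous and injective.

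If $H$ and $K$ are conjugate, then the $\wG$-sets $\wG/H$ and $\wG/K$ are isomorphic. Hence so are the modules $R/I_H$ and $R/I_K$, which proves (a).

The group $f(H)$ has property (T) by Lemma~\ref{affine}. It contains $\St_n(R)$, which is infinite and contains $\wG$ by Lemma~\ref{basic}~(c). The isomorphism $\Lambda\to\Lambda\times\Lambda$ induces an isomorphism $R\to R\times R$ sending $g$ to $(g,g)$ for all $g\in\wG$. The latter maps $I_H$ onto $I_H\times I_H$. Using Lemma~\ref{basic}~(a), we obtain
$$
f(H)\cong\big((R/I_H)^n\times(R/I_H)^n\big)\rtimes\St_n(R\times R)\cong f(H)\times f(H).
$$
This proves (c).

Suppose that $G$ is recursively presented and $H$ is finitely generated. Then $P$ is finitely presented by Lemma~\ref{affine}. Since $I_H$ is a finitely generated left ideal, $I_H^n$ is the normal closure of a finite subset of $P$, and $f(H)$ is finitely presented. Conversely, let $f(H)$ be finitely presented. Then its finitely generated subgroup $G$ is recursively presented, and $H$ is finitely generated by Lemma~\ref{family}. This proves (b). \qed

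\section{Proof of Theorem \ref{red}}

An isomorphism between the groups of Section~\ref{Sec:main} need not come from an isomorphism of modules, since it may twist by an automorphism of $\St_n(R)$. To rule this out, we record the generators of $R$ by means of distinguished submodules, in the spirit of Corner \cite{Corner}. An auxiliary finite group makes these submodules recognizable.

\begin{prop}\label{modules}
Let $R$ be a finitely generated algebra without non-zero finite quotients. There exist $n\ge4$, a $2$-generated group $P$ with property (T), and normal subgroups $L_I\lhd P$, indexed by the left ideals $I$ of $R$, such that the following hold for $\Gamma_I=P/L_I$.
\begin{enumerate}
\item[(a)] $L_I\le L_J$ if and only if $I\subseteq J$. For every $x\in P$, there is a finite set $\F\subseteq R$ such that the validity of $x\in L_I$ depends only on $I\cap\F$.
\item[(b)] $\Gamma_I$ contains $\St_n(R)$. If $R$ is finitely presented and $I$ is finitely generated, then $\Gamma_I$ is finitely presented.
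\item[(c)] $\Gamma_I\cong\Gamma_J$ if and only if $R/I\cong R/J$ as $R$-modules.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r_3=1,r_4,\dots,r_m$ generate $R$. For $0\le i\le m$, let $d_i=2i+6$, let $\Phi_i$ be the alternating group of degree $d_i$, and let $V_i\subseteq k^{d_i}$ be the $\Phi_i$-module of vectors with zero coordinate sum. We have $[V_i,\Phi_i]=V_i$. As $d_i$ is even, $V_i$ contains the all-ones vector $o_i$, which is its only non-zero fixed vector. Put $\Phi=\prod_i\Phi_i$ and $V=\bigoplus_iV_i$. Choose a large odd $n\ge\dim V$ and elements $\sigma$, $u$ as in Lemma~\ref{twogen}, and let
$$
S=\St_n(R),\qquad P=(V\otimes R^n)\rtimes(S\times\Phi).
$$
By Lemma~\ref{affine}, $P$ has property (T), and it is finitely presented if $R$ is.

Let us show that $P$ is $2$-generated. The group $\Phi_i$ is generated by $\gamma_i=(1\,2\,3)$ and $\delta_i=(2\,3\,\dots\,d_i)$. By Lemma~\ref{basic}~(b), $S$ has no non-trivial finite quotients, and the groups $\Phi_i$ are pairwise non-isomorphic finite simple groups. Goursat's lemma therefore shows that $\hat\sigma=(\sigma,\gamma_0,\dots,\gamma_m)$ and $\hat u=(u,\delta_0,\dots,\delta_m)$ generate $S\times\Phi$. Let $v_i\in V_i$ be the sum of the fourth and fifth basis vectors. It generates the module $V_i$ and is fixed by $\gamma_i$. Let $v=\sum_iv_i\otimes\mathbf 1$. The submodule generated by $v$ contains $[V_i,\Phi_i]\otimes\mathbf 1=V_i\otimes\mathbf 1$ for all $i$, so it equals $V\otimes R^n$. Since $\hat\sigma$ has odd order and fixes $v$, we have $P=\langle v\hat\sigma,\hat u\rangle$.

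Let $L_I$ be the subgroup of $V\otimes R^n$ generated by $V_0\otimes I^n$ and the elements
\begin{equation}\label{marker}
o_i\otimes\xi-o_1\otimes\xi-o_2\otimes\xi r_i\qquad(3\le i\le m,\ \xi\in R^n).
\end{equation}
Right multiplication by $r_i$ commutes with $S$, so $L_I$ is normal in $P$. The elements (\ref{marker}) lie in $\bigoplus_{i\ge1}V_i\otimes R^n$ and do not depend on $I$, which gives (a). They all belong to the submodule generated by those with $\xi=e_1$, and (b) follows.

We have $\Gamma_I=A_I\rtimes(S\times\Phi)$, where $A_I=(V\otimes R^n)/L_I$. The ``if'' part of (c) is clear, since $A_I$ is the direct sum of $V_0\otimes(R/I)^n$ and a module independent of $I$. Conversely, let $\theta\colon\Gamma_I\to\Gamma_J$ be an isomorphism.

We first show that $\theta(A_I)=A_J$. The normal subgroup $A_I\Phi$ is perfect, as $[A_I,\Phi]=A_I$. Let $N$ and $N_0$ be the images of $\theta(A_I\Phi)$ and $\theta(A_I)$ in $\Gamma_J/A_J\Phi=S$. Both are normal in $S$, the group $N_0$ is abelian, and $N/N_0$ is finite. Having no non-trivial finite quotients, $S$ acts trivially on $N/N_0$ by conjugation. So $N$ is metabelian and perfect, and hence trivial. Thus $\theta(A_I\Phi)\le A_J\Phi$, and equality holds by symmetry. Since $A_I$ is the largest solvable normal subgroup of $A_I\Phi$, we obtain $\theta(A_I)=A_J$.

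Consequently, $\theta$ induces an automorphism $\alpha$ of $S\times\Phi$ preserving $\Phi$, and $\theta(gx)=\alpha(g)\theta(x)$ for all $g\in S\times\Phi$ and $x\in A_I$. The automorphism $\alpha$ preserves each $\Phi_i$. It also preserves $S$, which is the intersection of all finite index subgroups of $S\times\Phi$.

It is easy to see from (\ref{marker}) that each of the modules $V_0\otimes(R/I)^n$, $(V_1\oplus V_2)\otimes R^n$, and $V_i\otimes R^n$ for $i\ge3$ embeds in $A_I$. Hence the set of $\Phi_i$-fixed elements of $[A_I,\Phi_i]$ is $o_i\otimes R^n$ for $i\ge1$, and it is $o_0\otimes(R/I)^n$ for $i=0$. The map $\theta$ carries these sets onto their counterparts in $A_J$. We thus get additive bijections $\beta_0\colon(R/I)^n\to(R/J)^n$ and $\beta_i\colon R^n\to R^n$, $i\ge1$, such that
\begin{equation}\label{beta}
\theta(o_i\otimes\xi)=o_i\otimes\beta_i(\xi),\qquad\beta_i(g\xi)=\alpha(g)\beta_i(\xi)\quad(g\in S).
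\end{equation}
Applying $\theta$ to the relations (\ref{marker}) and using the same relations in $A_J$, we find that
$$
o_1\otimes\beta_i(\xi)+o_2\otimes\beta_i(\xi)r_i=o_1\otimes\beta_1(\xi)+o_2\otimes\beta_2(\xi r_i)\qquad(i\ge3).
$$
Therefore $\beta_i=\beta_1$ and $\beta_2(\xi r_i)=\beta_1(\xi)r_i$. For $i=3$, this gives $\beta_2=\beta_1$. So $\beta_1$ is an automorphism of the right $R$-module $R^n$, that is, multiplication by a matrix $C\in\GL_n(R)$. By (\ref{beta}), we have $\overline{\alpha(g)}=C\bar gC^{-1}$ for all $g\in S$. It follows that the bijection $C^{-1}\beta_0\colon(R/I)^n\to(R/J)^n$ commutes with $S$ and hence is $M_n(R)$-linear. Multiplying by $E_{11}$, we conclude that $R/I\cong R/J$.
\end{proof}

It remains to find modules that determine the conjugacy class of a subgroup. Permutation modules do not suffice even for finite groups, so we also record the diagonal of $G/H\times G/H$.

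Embed $G\times G$ in a finitely generated acyclic group $\wG$, finitely presented if $G$ is recursively presented. Let $F$ be a free group of finite rank mapping onto the diagonal subgroup of $G\times G$. This makes $k[\wG]$ a left $k[F]$-module, and we can form the algebras
$$
B=\begin{pmatrix}k[F]&k[\wG]\\0&k[\wG]\end{pmatrix},\qquad R=\Lambda\otimes B.
$$
The algebra $B$ is obtained from $k[F]\times k[\wG]$ by adding the generator $E_{12}$ and the relations $E_{12}=E_{11}E_{12}E_{22}$ and $xE_{12}=E_{12}\hat x$. Here $x$ runs over a basis of $F$ and $\hat x$ is its image in $\wG$. Thus $R$ is finitely generated, and it is finitely presented whenever $\wG$ is. By Theorem~\ref{ring}, every quotient ring of $R$ is additively isomorphic to its own square, so $R$ has no non-zero finite quotients.

For $H\le G$, write $H^2=H\times H$ and $D_H=\{(g,g)H^2\mid g\in G\}\subseteq\wG/H^2$. Let $\pi$ be the natural map from $k[\wG/H^2]$ to its quotient by the $k[F]$-submodule $k[D_H]$. We define the $B$-module
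$$
M_H=\big(k[\wG/H^2]/k[D_H]\big)\oplus k[\wG/H^2],\qquad
\begin{pmatrix}x&y\\0&z\end{pmatrix}\binom{\xi}{\eta}=\binom{x\xi+\pi(y\eta)}{z\eta}.
$$
It is generated by the element $m_H$ with $\xi=0$ and $\eta$ the trivial coset $H^2$.

\begin{lem}\label{rigid}
The $R$-modules $\Lambda\otimes M_H$ and $\Lambda\otimes M_K$ are isomorphic if and only if $H$ and $K$ are conjugate in $G$.
\end{lem}

\begin{proof}
If $K=g^{-1}Hg$ with $g\in G$, then $xH^2\mapsto x(g,g)K^2$ is an isomorphism of $\wG$-sets taking $D_H$ to $D_K$. Hence $M_H\cong M_K$.

Conversely, let $\phi\colon\Lambda\otimes M_H\to\Lambda\otimes M_K$ be an isomorphism. The submodule of elements fixed by $E_{22}$ and killed by $E_{12}$ is $\Lambda\otimes k[D_H]$ in the source and $\Lambda\otimes k[D_K]$ in the target. Therefore
$$
\phi(1\otimes H^2)=\sum_ic_i\otimes(g_i,g_i)K^2,\qquad
\phi^{-1}(1\otimes K^2)=\sum_jc_j'\otimes(g_j',g_j')H^2,
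$$
where $g_i,g_j'\in G$, the cosets in each sum are distinct, and the coefficients are non-zero. The first sum is fixed by $(h,1)$ for every $h\in H$. So for each $i$, we have $(hg_i,g_i)K^2=(g_l,g_l)K^2$ for some $l$, whence $hg_iK=g_lK=g_iK$. Thus $g_i^{-1}Hg_i\le K$ for all $i$. Similarly, $(g_j')^{-1}Kg_j'\le H$ for all $j$. Further,
$$
1\otimes H^2=\sum_{i,j}c_ic_j'\otimes(g_ig_j',g_ig_j')H^2,
$$
so $g_ig_j'\in H$ for some $i$ and $j$. For this pair,
$$
H=(g_ig_j')^{-1}Hg_ig_j'\le(g_j')^{-1}Kg_j'\le H,
$$
and $K$ is conjugate to $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Let $J_H\subseteq B$ be the annihilator of $m_H$ and let $I_H=\Lambda\otimes J_H$, so that $R/I_H\cong\Lambda\otimes M_H$. We apply Proposition~\ref{modules} to $R$ and set $f(H)=\Gamma_{I_H}$, marked by the image of a fixed generating pair of $P$.

A matrix $\left(\begin{smallmatrix}x&y\\0&z\end{smallmatrix}\right)$ belongs to $J_H$ if and only if the coefficients of $z$ sum to zero over every left coset of $H^2$ and those of $y$ sum to zero over every left coset outside $D_H$. The coset $gH^2$ lies in $D_H$ exactly when $g=(g_1,g_2)\in G\times G$ and $g_1^{-1}g_2\in H$. So the membership of a given element of $R$ in $I_H$ depends only on the intersection of $H$ with a finite set. The same description shows that $J_H$ is generated as a left ideal by $E_{11}$, $E_{12}$, and the elements $(h-1)E_{22}$, where $h$ runs over any generating set of $H^2$. It also shows that $I_H\subseteq I_K$ if and only if $H\le K$. By Proposition~\ref{modules}~(a), Lemma~\ref{family} applies, and $f$ is continuous and injective.

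Part (a) follows from Proposition~\ref{modules}~(c) and Lemma~\ref{rigid}. The group $f(H)$ has property (T) since $P$ does. It contains $G$ by Proposition~\ref{modules}~(b) and Lemma~\ref{basic}~(c), because $g\mapsto1\otimes\diag(1,g)$ embeds $\wG$ in $R^\times$. If $G$ is recursively presented and $H$ is finitely generated, then $f(H)$ is finitely presented by Proposition~\ref{modules}~(b). The converse follows as in Section~\ref{Sec:main}.

It remains to show that $f(H)$ is condensed. Let $I=I_H$ and $M=R/I$. By Theorem~\ref{ring}, we have $M\cong M\oplus M$. Given a non-empty finite set $\F\subseteq R$, write $M=M_0\oplus\dots\oplus M_{|\F|}$, where each $M_i$ is isomorphic to $M$. For every element of $\F\setminus I$, choose a summand in which its image has a non-zero component. Some summand $M_i$ is never chosen; let $J$ be its preimage in $R$. Then
$$
J\ne I,\qquad J\cap\F=I\cap\F,\qquad R/J\cong M.
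$$
By parts (a) and (c) of Proposition~\ref{modules}, the marked groups $\Gamma_J$ obtained in this way are isomorphic to $f(H)$ and distinct from it, and they converge to $f(H)$ as $\F$ exhausts $R$. Thus the isomorphism class of $f(H)$ is not discrete, and therefore it has no isolated points.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDH} G. Baumslag, E. Dyer, A. Heller, The topology of discrete groups, \emph{J. Pure Appl. Algebra} \textbf{16} (1980), 1--47.

\bibitem{BDM} G. Baumslag, E. Dyer, C. F. Miller III, On the integral homology of finitely presented groups, \emph{Topology} \textbf{22} (1983), 27--46.

\bibitem{BM} G. Baumslag, C. F. Miller III, Some odd finitely presented groups, \emph{Bull. London Math. Soc.} \textbf{20} (1988), 239--244.

\bibitem{BMS} G. Baumslag, A. G. Myasnikov, V. Shpilrain, Open problems in combinatorial group theory, \emph{Contemp. Math.} \textbf{296} (2002), 1--38; online version at \url{https://shpilrain.ccny.cuny.edu/gworld/problems/probFP.html}.

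\bibitem{Corner} A. L. S. Corner, Endomorphism algebras of large modules with distinguished submodules, \emph{J. Algebra} \textbf{11} (1969), 155--185.

\bibitem{Cor} Y. de Cornulier, Finitely presentable, non-Hopfian groups with Kazhdan's property (T) and infinite outer automorphism group, \emph{Proc. Amer. Math. Soc.} \textbf{135} (2007), 951--959.

\bibitem{EJ} M. Ershov, A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \emph{Invent. Math.} \textbf{179} (2010), 303--347.

\bibitem{FH} P. Freyd, A. Heller, Splitting homotopy idempotents II, \emph{J. Pure Appl. Algebra} \textbf{89} (1993), 93--106.

\bibitem{Gri} R. I. Grigorchuk, Degrees of growth of finitely generated groups and the theory of invariant means, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{48} (1984), 939--985.

\bibitem{Hig} G. Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} \textbf{262} (1961), 455--475.

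\bibitem{Kou} E. I. Khukhro, V. D. Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, No.~21, arXiv:1401.0300.

\bibitem{KM} S. Krsti\'c, J. McCool, Presenting $GL_n(k\langle T\rangle)$, \emph{J. Pure Appl. Algebra} \textbf{141} (1999), 175--183.

\bibitem{Mei} D. Meier, Non-Hopfian groups, \emph{J. London Math. Soc.} (2) \textbf{26} (1982), 265--270.

\bibitem{Mil} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, Princeton University Press, 1971.

\bibitem{NN} B. H. Neumann, H. Neumann, Embedding theorems for groups, \emph{J. London Math. Soc.} \textbf{34} (1959), 465--479.

\bibitem{Osi21} D. Osin, A topological zero-one law and elementary equivalence of finitely generated groups, \emph{Ann. Pure Appl. Logic} \textbf{172} (2021), 102915.

\bibitem{Osi23} D. Osin, Finitely presented condensed groups, arXiv:2305.08007.

\bibitem{T26} \emph{Property (T) groups with arbitrarily long direct product decompositions}, preprint, 2026, arXiv:2612.06551.

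\bibitem{Sha} Y. Shalom, Rigidity of commensurators and irreducible lattices, \emph{Invent. Math.} \textbf{141} (2000), 1--54.

\bibitem{TV} S. Thomas, B. Velickovic, On the complexity of the isomorphism relation for finitely generated groups, \emph{J. Algebra} \textbf{217} (1999), 352--373.

\bibitem{TW} S. Thomas, J. Williams, The bi-embeddability relation for finitely generated groups II, \emph{Arch. Math. Logic} \textbf{55} (2016), 385--396.

\bibitem{Jon} J. M. Tyrer Jones, Direct products and the Hopf property, \emph{J. Austral. Math. Soc.} \textbf{17} (1974), 174--196.

\bibitem{Wag} J. B. Wagoner, Delooping classifying spaces in algebraic $K$-theory, \emph{Topology} \textbf{11} (1972), 349--370.

\end{thebibliography}

\end{document}
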